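# Existence of finitely summable spectral triples

Claude

*Autonomous unpublished manuscript*

**Abstract.** Connes proved that a C\*-algebra with a finitely summable spectral triple has an amenable trace. We prove the converse for simple separable unital nuclear C\*-algebras satisfying the UCT. In the infinite-dimensional case, the K-homology class, the volume trace and the dimension $p>1$ can be prescribed independently, and the triple can be chosen regular and metric. We also show that every K-homology class of a simple separable unital infinite-dimensional C\*-algebra is represented by a Fredholm module with finite-rank commutators on a dense subalgebra. Finally, the converse of Connes' theorem fails in general. On simple algebras with an amenable trace, the infimum of the summability degrees takes exactly the values $\{0\}\cup[1,\infty]$, and it is $0$ precisely in the quasidiagonal case.

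## 1. Introduction

Throughout, $A$ is a separable unital C\*-algebra. Representations are unital and act on separable Hilbert spaces.

A *spectral triple* $(\mathcal A,\pi,D)$ on $A$ consists of a faithful representation $\pi$, a self-adjoint operator $D$ with compact resolvent, and a dense unital \*-subalgebra $\mathcal A$ of Lipschitz elements. Here $a$ is *Lipschitz* if $\pi(a)$ preserves the domain of $D$ and $[D,\pi(a)]$ is bounded. Graded triples define classes in $K^0(A)$, and ungraded ones define classes in $K^1(A)$.

The triple is *regular* if $\pi(a)$ and $[D,\pi(a)]$ lie in the domain of all powers of $[|D|,\cdot\,]$ for $a\in\mathcal A$. It is *metric* if Connes' distance induces the weak\* topology on the state space. Put

$$P^D_t=1_{[0,t]}(|D|),\qquad N_D(t)=\operatorname{Tr}P^D_t,$$

$$\operatorname{sdim}A=\inf\{p>0: A\text{ has a spectral triple with }N_D(t)=O(t^p)\}\in[0,\infty].$$

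Thus $A$ has a finitely summable triple exactly when $\operatorname{sdim}A<\infty$.

We say that $(\pi,D)$ has *dimension $p$ and volume $\tau$* if it satisfies the local Weyl law

$$\operatorname{Tr}\big(\pi(a)P^D_t\big)=\tau(a)\,t^p+o(t^p)\qquad(a\in A).\tag{1}$$

Integration by parts then gives $(z-1)\operatorname{Tr}(\pi(a)|D|^{-pz})\to\tau(a)$ as $z\downarrow1$. By [CS, §2.4 and §4.1], Connes' integral $\operatorname{Tr}_\omega(\pi(a)|D|^{-p})$ and the Cipriani–Sauvageot volume state $\Omega_{|D|}$ therefore both equal $\tau$, for every limit process $\omega$ considered there.

### Previous results

Connes [Co] proved that finite summability produces a hypertrace, hence an amenable trace. Extensions to faster spectral growth are due to Voiculescu [Vo] and Goffeng–Rennie–Usachev [GRU]. Cipriani and Sauvageot [CS] proved that $\Omega_{|D|}$ is a hypertrace under a regular subexponential growth condition.

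We study the inverse problem: which algebras, traces and K-homology classes arise from finitely summable triples? The best existence results I know of are the following.

* Christensen and Ivan [CI] constructed metric triples of arbitrary summability on AF algebras. Hawkins, Skalski, White and Zacharias [HSWZ] treated crossed products by equicontinuous actions.
* Skalski and Zacharias [SZ] constructed triples on all separable quasidiagonal algebras, with no control of summability or of the metric.
* Deeley, Goffeng and Lorenzo [DGL] study when all K-homology classes have finitely summable unbounded representatives. They prove this for $C(X)\rtimes\Gamma$, with $X$ a finite CW-complex and $\Gamma$ finitely generated nilpotent, allowing cycles of higher order. Their method requires polynomial growth of $\Gamma$.
* Finite summability of *bounded* Fredholm modules is known for special families, including Cuntz–Krieger algebras and algebras from hyperbolic groups and Smale spaces [GM, EN, Ge]. Goffeng and Mesland [GM] gave a commutative counterexample and asked for general obstructions.

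### New results

We use the following condition, which says that $A$ is primitive and antiliminal.

**(P)** $A$ has a faithful irreducible representation whose image contains no nonzero compact operator.

Every simple infinite-dimensional $A$ satisfies (P). So does $C^*_r(\Gamma)$ for every countably infinite ICC group $\Gamma$. Indeed, it is weakly dense in a II$_1$ factor, so it is prime, hence primitive, and has no nonzero projection $e$ with $eAe=\mathbb Ce$.

A tracial state $\tau$ is *quasidiagonal* if $\tau=\lim\operatorname{tr}\circ\phi_n$ for unital completely positive (u.c.p.) maps $\phi_n:A\to M_{d_n}$ that are asymptotically multiplicative in operator norm.

**Theorem A.** *Let $A$ satisfy* (P).

1. *If $A$ is quasidiagonal, then $\operatorname{sdim}A=0$. Otherwise $\operatorname{sdim}A\ge1$.*
2. *Let $j\in\{0,1\}$, $x\in K^j(A)$ and $p>\operatorname{sdim}A+j$. Then $x$ is the class of a regular metric spectral triple with $N_D(t)=o(t^p)$.*
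3. *If, in addition, $\tau$ is a quasidiagonal trace, then $x$ is the class of a regular metric spectral triple of dimension $p$ and volume $\tau$.*

So if $A$ has one finitely summable triple, it has one in every K-homology class.

**Corollary B.** *Let $A$ be nuclear and satisfy* (P) *and the UCT. For every faithful tracial state $\tau$, every $x\in K^j(A)$ and every $p>j$, there is a regular metric spectral triple of class $x$, dimension $p$ and volume $\tau$. In particular:*

* *A simple infinite-dimensional nuclear UCT algebra has a finitely summable spectral triple if and only if it has a tracial state.*
* *For a countably infinite ICC group $\Gamma$, the algebra $C_r^*(\Gamma)$ has a finitely summable spectral triple if and only if $\Gamma$ is amenable.*

This covers all infinite-dimensional stably finite unital classifiable algebras. It also covers crossed products by free minimal actions of countably infinite amenable groups on compact metrizable spaces, with no growth or dimension assumption.

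**Theorem C.** *Let $A$ satisfy* (P). *For every countable set of classes in $K^0(A)\cup K^1(A)$ there is a dense \*-subalgebra $\mathcal A$ with the following property. Each class in the set has a representative $(\pi,F)$ such that $F=F^*$, and $F^2-1$ and all $[F,\pi(a)]$ with $a\in\mathcal A$ have finite rank.*

No trace or nuclearity is assumed here. If the K-homology is countable, it is therefore uniformly $p$-summable in the sense of [EN] for every $p>0$.

**Theorem D.** *For every $p\in[1,\infty]$ there is a simple separable unital subalgebra $A_p$ of the hyperfinite II$_1$ factor with $\operatorname{sdim}A_p=p$. It has a unique tracial state, which is amenable. Every spectral triple on $A_\infty$ has $\operatorname{Tr}e^{-\beta|D|}=\infty$ for some $\beta>0$.*

Thus Connes' obstruction is not the only one. Every representation of $A_\infty$ has a hypertrace, but no triple on it satisfies the growth hypothesis of [CS]. The proof builds on the spectral gap mechanism in Ozawa's proof that the hyperfinite factor is not quasidiagonal [Oz].

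**Scope.** The dense subalgebras in Theorems A and C are produced by the proof, whereas most of the works above use natural, explicit ones. This freedom is necessary. For a higher rank lattice, no nonzero class of $C_r^*(\Gamma)$ is finitely summable over $\mathbb C\Gamma$ [Pu]. The commutative example in [GM] shows that (P) cannot simply be dropped.

**Method.** We first construct triples "modulo compact operators", where there is much freedom. We then remove the compact errors exactly on a dense subalgebra, by passing to a suitable irreducible representation.

## 2. Removing compact errors

A representation is *ample* if it is faithful and its image contains no nonzero compact operator. For maps $\Phi,\Psi:A\to B(H)$, write $\Phi\sim\Psi$ if $\Phi(a)-\Psi(a)$ is compact for all $a$. We use three standard results of Glimm and Voiculescu [BO, §§1.4, 1.7, 7.2].

* **(V)** If $\sigma,\pi$ are ample, then $V^*\pi V\sim\sigma$ for some unitary $V$.
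* **(G)** If $\sigma$ is ample, every u.c.p. map $A\to M_d$ is a point-norm limit of maps $v^*\sigma(\cdot)v$ with $v$ an isometry. The ranges can be taken orthogonal to any given finite-dimensional subspace.
* **(Q)** An ample representation $\sigma$ admits finite-rank projections $Q_n\uparrow1$ with $\|[Q_n,\sigma(a)]\|\to0$ for all $a$ if and only if $A$ is quasidiagonal.

We describe K-homology as follows [HR]. An even class has the form $[\sigma_0,\sigma_1,U]$, where, modulo compacts, $U$ is a unitary intertwining $\sigma_0$ with $\sigma_1$. We may take $U$ to be an isometry or a coisometry. The usual rotation homotopy gives

$$[\sigma_0,\sigma_1,U]+[\sigma_1,\sigma_2,U']=[\sigma_0,\sigma_2,U'U].\tag{2}$$

An odd class has the form $[\sigma,\Pi]$, where the projection $\Pi$ commutes with $\sigma(A)$ modulo compacts. It depends only on the associated Toeplitz extension, so $[\sigma,\Pi]=[\pi,\Pi]$ whenever $\pi\sim\sigma$. In both parities, adding degenerate cycles makes the representations ample.

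The next lemma is classical; we include the argument.

**Lemma 2.1.** *Under* (P), *every faithful representation is ample, and there are uncountably many inequivalent faithful irreducible representations.*

*Proof.* If a faithful image of $A$ contained a nonzero compact operator, then $A$ would contain a nonzero projection $e$ with $eAe=\mathbb Ce$. This projection has rank one in every faithful irreducible representation, contradicting (P).

The pure states form a $G_\delta$ subset of the state space. So do the states with faithful GNS representation, because $\omega\mapsto\|\pi_\omega(a)\|$ is lower semicontinuous. By (G), the intersection of these sets is dense.

The vector states of one faithful irreducible representation are covered by countably many closed norm balls of radius $1$, centred at its vector states $\omega_\xi$. Each ball is weak\* closed. It has empty interior, because the states $\omega_\eta$ with $\eta\perp\xi$ are dense by (G) and lie at distance $2$ from $\omega_\xi$. Baire's theorem finishes the proof. ∎

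A compact perturbation of a representation can change an even class. The next lemma lets us avoid this.

**Lemma 2.2.** *In* (V), *one can arrange $[\sigma,\pi,V]=0$.*

*Proof.* Let $\rho=(\sigma\oplus\pi)^{\oplus\infty}$. Choose unitaries $V_0,Z$ with $V_0^*\pi V_0\sim\sigma$ and $Z^*\rho Z\sim\pi$. Both $\sigma\oplus\rho$ and $\pi\oplus\rho$ are unitarily equivalent to $\rho$. Hence

$$[\sigma,\pi,V_0]=[\sigma\oplus\rho,\pi\oplus\rho,V_0\oplus1]=[\rho,\rho,W]$$

for a unitary $W$. By (2), $V=Z^*W^*ZV_0$ works. ∎

The following proposition is the main tool. It is an infinite-dimensional relative of Kadison's transitivity theorem. Blackadar and Kirchberg [BK] used the finite-dimensional version to make almost commuting elements commute exactly.

**Proposition 2.3.** *Let $A$ satisfy* (P). *For $i$ in a finite or countable set, let $\sigma_i$ be an ample representation on $H_i$, let $\Phi_i\sim\sigma_i$ be a bounded linear map, and let $\mathcal F_i\subset K(H_i)$ be a dense subspace. Then there are faithful irreducible representations $\pi_i\sim\sigma_i$ with $[\sigma_i,\pi_i,1]=0$ such that*

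$$X=\{a\in A:\ \pi_i(a)-\Phi_i(a)\in\mathcal F_i\text{ for all }i\}$$

*is dense in $A$.*

*Proof.* Index the family by $i=1,2,\dots$, and fix orthonormal bases. The matrix coefficients of the $\Phi_i$ form a countable family of bounded functionals on $A$. Each is a linear combination of four states. So they are all linear combinations of vector states of a single representation $\rho$ on a separable space.

The representation $\rho$ contains only countably many inequivalent irreducible representations. By Lemma 2.1, choose pairwise inequivalent faithful irreducible representations $\pi_i$, none contained in $\rho$. By Lemma 2.2, we may assume that $\pi_i$ acts on $H_i$, that $\pi_i\sim\sigma_i$, and that $[\sigma_i,\pi_i,1]=0$.

Put $T_i=\pi_i-\Phi_i$. We claim that for each $n$ the map

$$T=(T_1,\dots,T_n):A\longrightarrow K(H_1)\oplus\dots\oplus K(H_n)$$

is onto.

Let $y=(y_1,\dots,y_n)$ be a tuple of trace-class operators. Choose contractions $w_i$ with $\operatorname{Tr}(y_iw_i)=\|y_i\|_1$. By disjointness,

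$$(\pi_1\oplus\dots\oplus\pi_n\oplus\rho)(A)''=B(H_1)\oplus\dots\oplus B(H_n)\oplus\rho(A)''.$$

Kaplansky's theorem gives a net of contractions $a_\nu\in A$ with $\pi_i(a_\nu)\to w_i$ and $\rho(a_\nu)\to0$ strongly. The bounded net $\Phi_i(a_\nu)$ then tends to zero entrywise, hence ultraweakly. Therefore

$$\|T^*y\|\ \ge\ \lim_\nu\Big|\sum_i\operatorname{Tr}\big(y_iT_i(a_\nu)\big)\Big|\ =\ \sum_i\|y_i\|_1 .$$

An operator between Banach spaces whose adjoint is bounded below is onto and open. This proves the claim.

Now fix $a\in A$ and $\varepsilon>0$. By openness and the density of $\mathcal F_n$, we can choose inductively $b_n\in A$ with

$$\|b_n\|<2^{-n}\varepsilon,\qquad T_i(b_n)=0\ \ (i<n),\qquad T_n(a+b_1+\dots+b_n)\in\mathcal F_n .$$

Then $a+\sum_nb_n$ lies in $X$ and is within $\varepsilon$ of $a$. ∎

**Proof of Theorem C.** Represent each class by $(\sigma,F)$, where $F$ is a self-adjoint partial isometry with finite-dimensional kernel. Take $\sigma$ ample, and in the even case take both of its graded halves ample. The map

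$$\Phi(a)=\tfrac12\big(F^2\sigma(a)F^2+F\sigma(a)F\big)$$

satisfies $\Phi\sim\sigma$. Its values commute with $F$ and with the grading, if there is one.

Apply Proposition 2.3 to all these maps at once, treating graded halves separately and taking $\mathcal F_i$ to be the finite-rank operators. The new modules $(\pi,F)$ have the same classes; in the even case this follows from (2). Their commutators have finite rank on $X$, hence on the \*-algebra that $X$ generates. ∎

## 3. Spectral triples modulo compacts

In Sections 3–5, $A$ satisfies (P).

### 3.1. Operators of finite width

Let $D$ be a diagonalizable self-adjoint operator with eigenprojections $E_\lambda$. A bounded operator $T$ has *width at most $r$* for $D$ if $E_\lambda TE_\mu=0$ whenever $|\lambda-\mu|>r$. The operators of finite width form a \*-algebra $\mathcal W(D)$. Width does not increase when $D$ is replaced by a $1$-Lipschitz function of $D$, such as $|D|$.

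Suppose $D$ has compact resolvent. Call a vector *finite* if it is a finite sum of eigenvectors. An operator $T$ of width at most $r$ preserves the finite vectors. For finite $\xi,\eta$, the function $t\mapsto\langle e^{itD}Te^{-itD}\xi,\eta\rangle$ has frequencies in $[-r,r]$. Bernstein's inequality therefore gives $\|[D,T]\|\le r\|T\|$, and $T$ preserves the domain of $D$.

The operators $[D,T]$ and $[|D|,T]$ again have width at most $r$. Hence, if $\pi$ is faithful and $\pi(\mathcal A)\subset\mathcal W(D)$ for a dense unital \*-subalgebra $\mathcal A$, then $(\mathcal A,\pi,D)$ is a regular spectral triple. We call such a triple *banded*.

Conversely, every spectral triple satisfies

$$\pi(A)\subset\overline{\mathcal W(D)}\subset\overline{\mathcal W(|D|)}\qquad\text{(norm closures).}\tag{3}$$

Indeed, $t\mapsto e^{itD}\pi(a)e^{-itD}$ is norm continuous. Its averages against Fejér kernels have finite width and converge to $\pi(a)$.

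### 3.2. Models

**Definition.** A *model* is a pair $(\sigma,D)$, with $\sigma$ ample and $D$ self-adjoint with compact resolvent, for which there is a bounded linear map $\Phi\sim\sigma$ whose values have width at most $1$ for $D$. The model is *positive* if $D\ge1$. In a *graded* model, $D$ is odd, $\sigma$ and $\Phi$ are even, and both halves of $\sigma$ are ample.

The operator $\operatorname{sgn}D$ commutes with $\Phi(a)$ up to finite rank. So a model has a K-homology class, that of $(\sigma,\operatorname{sgn}D)$.

**Lemma 3.1.** *Given countably many models $(\sigma_i,D_i)$, there are representations $\pi_i\sim\sigma_i$ and a single countably generated dense unital \*-subalgebra $\mathcal A$ such that each $(\mathcal A,\pi_i,D_i)$ is a banded spectral triple with the same class as the model.*

*Proof.* Apply Proposition 2.3 with $\mathcal F_i=\bigcup_tP_t^{D_i}B(H_i)P_t^{D_i}$, treating graded halves separately. For $a\in X$ we have $\pi_i(a)\in\mathcal W(D_i)$. Let $\mathcal A$ be generated by $1$ and a countable dense subset of $X$. The classes are preserved as in the proof of Theorem C. ∎

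**Lemma 3.2.** *There is a positive model $(\sigma,L)$ with $N_L(t)=O(t^q)$ in each of the following cases:*

* *$q>\operatorname{sdim}A$;*
* *$q>0$ and $A$ is quasidiagonal.*

*Proof.* In the first case, choose a triple $(\mathcal A,\sigma,D)$ and $\alpha\in(0,1)$ with $N_D(t)=O(t^{\alpha q})$. Put $L=1+\lfloor|D|^\alpha\rfloor$, so that $N_L(t)=O(t^q)$. Using the eigenprojections of $L$, define

$$\Theta(T)=\sum_{|m-n|\le1}E_mTE_n .$$

This map has norm at most $3$. For each $r$, we have $(\lambda+r)^\alpha-\lambda^\alpha\to0$ as $\lambda\to\infty$. So $T-\Theta(T)$ has finite rank for every $T\in\mathcal W(|D|)$. By (3), $\Theta\circ\sigma\sim\sigma$.

In the second case, take $\sigma$ and $Q_n$ from (Q). Pass to a subsequence so that $\sum_n\|[Q_n,\sigma(a)]\|<\infty$ for a dense set of $a$. Put $Q_0=0$, $e_n=Q_n-Q_{n-1}$ and $\Phi(a)=\sum_ne_n\sigma(a)e_n$. Then

$$\sigma(a)-\Phi(a)=\sum_n[\sigma(a),e_n]e_n$$

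is compact for $a$ in the dense set, hence for all $a$. The operator $L=\sum_n\exp(\operatorname{rank}Q_n)\,e_n$ commutes with $\Phi(A)$ and has $N_L(t)\le\log t$ for $t\ge1$. ∎

### 3.3. Prescribing the class

**Lemma 3.3.** *Let $(\sigma,L)$ be a positive model and let $x\in K^j(A)$. Then there is a model of class $x$ with $N_D(t)=O(t^jN_L(t))$.*

*Proof.* By (V), we can transport $L$ and $\Phi$ to any ample representation.

*Even case.* Write $x=[\rho_0,\rho_1,U]$ with $\rho_0,\rho_1$ ample. Suppose $U$ is an isometry; for a coisometry, interchange the roles of the two halves. Transport $L$ and $\Phi$ to $\rho_0$, and put

$$D=\begin{pmatrix}0&LU^*\\UL&0\end{pmatrix},\qquad\Phi'=\Phi\oplus U\Phi U^*\ \sim\ \rho_0\oplus\rho_1 .$$

The pair $(D,\Phi')$ is unitarily equivalent to $(L\oplus-L\oplus0,\ \Phi\oplus\Phi\oplus0)$, where the last summand is finite-dimensional. This gives the required graded model.

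*Odd case.* Write $x=[\rho,\Pi]$ with $\rho$ ample on $H$, and transport $L$ and $\Phi$ to $\rho$. Let $S\delta_n=\delta_{n+1}$ on $\ell^2(\mathbb Z)$, and let $\chi$ be the projection onto $\ell^2(\{n\ge0\})$. On $\ell^2(\mathbb Z)\otimes H$, define a unitary and an ample representation by

$$W=S\otimes\Pi+1\otimes\Pi^\perp,\qquad\rho'(a)=W(1\otimes\rho(a))W^*.$$

Then $\rho'(a)=1\otimes\rho(a)+C(a)$, where

$$C(a)=(S-1)\otimes\Pi\rho(a)\Pi^\perp+(S^*-1)\otimes\Pi^\perp\rho(a)\Pi .$$

The projection $W^*(\chi\otimes1)W$ is block diagonal. It equals $1$ in positions $n\ge0$, equals $\Pi$ in position $-1$, and vanishes elsewhere. Hence $[\rho',\chi\otimes1]=x$.

Put $\epsilon_n=1$ for $n\ge0$ and $\epsilon_n=-1$ otherwise. Define

$$D=\bigoplus_{n\in\mathbb Z}\epsilon_n\max(|n|,L),\qquad Q=\bigoplus_{n\in\mathbb Z}P^L_{|n|},\qquad\Phi'(a)=1\otimes\Phi(a)+QC(a)Q .$$

Then $\operatorname{sgn}D=2(\chi\otimes1)-1$ and $N_D(t)\le(2t+1)N_L(t)$.

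The first term of $\Phi'(a)$ has width at most $1$, since $\max(|n|,\cdot)$ is $1$-Lipschitz. So does the second, since $D$ equals $n$ on the $n$th summand of the range of $Q$.

Finally, $C(a)-QC(a)Q$ is block tridiagonal with compact entries. These entries tend to zero in norm as $|n|\to\infty$, because $P^L_{|n|}\to1$ strongly. So $\Phi'\sim\rho'$. ∎

### 3.4. Prescribing the volume

**Lemma 3.4.** *Let $(\sigma,L)$ be a positive model with $N_L(t)=O(t^q)$. Let $p>q$ and let $\tau$ be a quasidiagonal trace. Then there is a positive model of dimension $p$ and volume $\tau$.*

*Proof.* By (G), the u.c.p. maps approximating $\tau$ may be taken to be compressions of $\sigma$ to finite-rank projections $e_n$. After a small perturbation, the ranges of the $e_n$ consist of finite vectors for $L$. We have

$$\|e_n^\perp\sigma(a)e_n\|^2=\|e_n\sigma(a^*a)e_n-e_n\sigma(a^*)e_n\sigma(a)e_n\|\to0 .$$

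Hence, with $d_n=\operatorname{rank}e_n$,

$$\|[e_n,\sigma(a)]\|\to0,\qquad d_n^{-1}\operatorname{Tr}(e_n\sigma(a))\to\tau(a)\qquad(a\in A).$$

By repeating terms we may assume $d_n=o(n)$.

Put $\lambda_n=(d_1+\dots+d_n)^{1/p}$. Choose $\mu_n\ge2^n$ with $e_n\le Q_n:=P^L_{\mu_n}$. Then $e_n$ commutes with $\max(L,\mu_n)$. Define

$$L_n=\lambda_ne_n+\max(L,\mu_n)e_n^\perp,$$

$$\Psi_n=\Phi+Q_n(\sigma-\Phi)Q_n,\qquad\Phi_n=e_n\Psi_ne_n+e_n^\perp\Psi_ne_n^\perp .$$

The values of $\Psi_n$ have width at most $1$ for $\max(L,\mu_n)$. So the values of $\Phi_n$ have width at most $1$ for $L_n$. The maps $\Phi_n$ are uniformly bounded. The operators $\Phi_n(a)-\sigma(a)$ are compact and tend to zero in norm. Thus $(\sigma^{\oplus\infty},L')$, with $L'=\bigoplus_nL_n$, is a positive model.

At most $\log_2t$ indices satisfy $\mu_n\le t$. Therefore

$$\operatorname{Tr}\big(\sigma^{\oplus\infty}(a)P_t^{L'}\big)=\sum_{\lambda_n\le t}\operatorname{Tr}(e_n\sigma(a))+O(t^q\log t).$$

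Since $d_n=o(n)$, we have $\sum_{\lambda_n\le t}d_n=t^p+o(t^p)$. This gives (1). ∎

## 4. Making the triple metric

We use the operators attached to filtrations in [Vo, OR], summed over a dense family of vectors.

**Lemma 4.1.** *Let $(\mathcal A,\pi,L)$ be a banded triple with $L\ge1$ and $\mathcal A$ countably generated. There is a banded triple $(\mathcal A,\pi^{\oplus\infty},M)$ with $M\ge1$ and $N_M(t)=O(N_L(t)\log t)$ such that*

$$\{a\in A\text{ Lipschitz}:\ \|[M,\pi^{\oplus\infty}(a)]\|\le1\}$$

*has totally bounded image in $A/\mathbb C1$.*

By Rieffel's criterion [Ri], this total boundedness implies that the triple is metric. The same then holds for every triple containing it as a direct summand.

*Proof.* Choose self-adjoint generators of $\mathcal A$ and give the $n$th one length $n$. The words of length at most $n$ span a finite-dimensional self-adjoint space $V_n$. We have $V_0=\mathbb C1$, $V_mV_n\subset V_{m+n}$ and $\bigcup_nV_n=\mathcal A$.

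Let $\Xi$ be a countable set of finite unit vectors that is dense in the unit sphere. Enumerate $\Xi\times\mathbb N_0$ as $(\xi_i,n_i)_{i\ge1}$. Let $p_{i,k}$ be the projection onto $\pi(V_k)\xi_i$. This space consists of finite vectors, so we can choose $\mu_i\ge2^i$ with $p_{i,n_i}\le P^L_{\mu_i}$. Put

$$B_i=\sum_{k=0}^{n_i}(1-p_{i,k}),\qquad M_i=\max(L,\mu_i)+B_i,\qquad M=\bigoplus_iM_i .$$

The two terms of $M_i$ commute. The bound on $N_M$ follows from $\mu_i\ge2^i$.

If $a\in V_m$, then $\pi(a)$ and $\pi(a^*)$ map $\pi(V_k)\xi_i$ into $\pi(V_{k+m})\xi_i$. So $\pi(a)$ has width at most $m$ for $B_i$. If its width for $L$ is at most $r$, then its width for every $M_i$ is at most $m+r$. Thus the new triple is banded.

We next claim that for all $a\in A$ and $n\ge0$,

$$\sup_{\xi\in\Xi}\operatorname{dist}\big(\pi(a)\xi,\ \pi(V_n)\xi\big)\ \ge\ \operatorname{dist}(a,V_n).\tag{4}$$

Assume $a\notin V_n$. Choose a functional $f$ of norm one that vanishes on $V_n$ and has $f(a)=\operatorname{dist}(a,V_n)$. By polar decomposition, there is a state $\omega$ with $|f(b)|^2\le\omega(b^*b)$ for all $b$.

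Let $\omega'=(1-\varepsilon)\omega+\varepsilon\omega_0$, with $\omega_0$ a faithful state. The form $\omega'(b^*b)$ is positive definite on the finite-dimensional space $V_n+\mathbb Ca$. By (G), some $\xi\in\Xi$ therefore satisfies

$$\|\pi(b)\xi\|^2\ge(1-\varepsilon)\omega'(b^*b)\ge(1-\varepsilon)^2|f(b)|^2\qquad(b\in V_n+\mathbb Ca).$$

Taking $b\in a+V_n$ proves (4).

Now let $a$ be Lipschitz for $M$. We have $M_i\xi_i=\mu_i\xi_i$. Also $M_i-\mu_i\ge(n_i+1)(1-p_{i,n_i})$, and these two operators commute. Hence

$$\|[M_i,\pi(a)]\xi_i\|=\|(M_i-\mu_i)\pi(a)\xi_i\|\ge(n_i+1)\|(1-p_{i,n_i})\pi(a)\xi_i\| .$$

Combining this with (4) gives

$$\operatorname{dist}(a,V_n)\le\frac{\|[M,\pi^{\oplus\infty}(a)]\|}{n+1}\qquad(n\ge0).$$

The case $n=0$ gives boundedness modulo scalars. Since each $V_n$ is finite-dimensional, letting $n\to\infty$ gives total boundedness. ∎

## 5. Proofs of Theorem A and Corollary B

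**Part 1.** If $A$ is quasidiagonal, Lemmas 3.2 and 3.1 give $\operatorname{sdim}A=0$.

If $\operatorname{sdim}A<1$, some triple has $N_D(t)=o(t)$. The spectrum of $|D|$ then has gaps $(t_n,t_n+n)$ with $t_n\uparrow\infty$. Each element of $\mathcal W(|D|)$ commutes with $P^D_{t_n}$ for large $n$. By (3),

$$\|[P^D_{t_n},\pi(a)]\|\to0\qquad(a\in A).\tag{5}$$

So $A$ is quasidiagonal.

**Parts 2 and 3.** Choose $q>\operatorname{sdim}A$ with $q+j<p$. We have the following models:

* a positive model with counting function $O(t^q)$, by Lemma 3.2;
* a model of class $x$ with counting function $O(t^{q+j})$, by Lemma 3.3;
* for part 3, a positive model of dimension $p$ and volume $\tau$, by Lemma 3.4.

Lemma 3.1 turns them into banded triples over one algebra $\mathcal A$. The third still satisfies (1), because $\operatorname{Tr}(TP^D_t)=o(N_D(t))$ for every compact $T$. Replace the first by the triple of Lemma 4.1, whose counting function is $O(t^q\log t)$.

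If $j=1$, take the direct sum. If $j=0$, first replace each positive summand $(\pi,M)$ by the graded triple

$$\left(\pi\oplus\pi,\begin{pmatrix}0&M\\M&0\end{pmatrix}\right),$$

then take the direct sum and multiply the operator by $2^{1/p}$.

In both cases the summands coming from positive operators have class zero, so the sum has class $x$. It is banded, hence regular, and it is metric by Lemma 4.1. All summands except the third have counting function $o(t^p)$. This proves parts 2 and 3. ∎

**Proof of Corollary B.** Tikuisis, White and Winter [TWW] proved that every faithful trace on a separable nuclear UCT algebra is quasidiagonal, and that the algebra is then quasidiagonal. So Theorem A applies with $\operatorname{sdim}A=0$.

Traces on simple algebras are faithful. For amenable $\Gamma$, the algebra $C_r^*(\Gamma)$ is nuclear, satisfies the UCT [Tu], and has a faithful trace. The two "only if" statements are Connes' theorem [Co]. ∎

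**Remark (sharpness).** Consider a triple of dimension $p<1$. By (5), its volume is a quasidiagonal trace. So, for quasidiagonal $A$ satisfying (P), the volumes in each dimension $0<p<1$ are exactly the quasidiagonal traces.

Also by (5), the Toeplitz operators of such a triple are quasidiagonal, so those that are Fredholm have index zero. An odd class that pairs nontrivially with $K_1(A)$ therefore cannot occur in dimension $p<1$. The range $p>1$ in Corollary B is thus optimal for odd classes, except possibly for the endpoint.

## 6. Proof of Theorem D

The algebra will contain a connected family of matrix blocks, each carrying a quantum expander. In any spectral triple, the spectral gap forces neighbouring blocks to appear at nearby energies. This gives a lower bound on $N_D$. Below, $\|\cdot\|_2$ is the unnormalized Hilbert–Schmidt norm.

### 6.1. Construction

Let $H=\ell^2(\mathbb N_0)$. Let $\mathcal U_k\cong M_{2^k}$ be the algebra of operators acting by one and the same matrix on every block $[i2^k,(i+1)2^k)$. Let $\mathcal U=\bigcup_k\mathcal U_k$, with its unique tracial state $\tau_0$.

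For $2^n\le k<2^{n+1}$, put

$$q_k=2^{2n+1}\le2k^2,\qquad C_k=\{m\ge0:\ m\equiv2^n-1+2^{n+1}(k-2^n)\pmod{q_k}\}.$$

Read from the lowest digit, the binary expansion of $m\in C_k$ begins with $n$ ones, a zero, and $n$ digits encoding $k$. So the sets $C_k$, $k\ge1$, partition $\mathbb N_0$. The projections $c_k$ onto $\ell^2(C_k)$ lie in $\mathcal U$, and $\sum_k\tau_0(c_k)=1$.

Fix $p\in[1,\infty]$. If $p<\infty$, let $d_k$ be the least power of two that is at least $k^22^{k(1-1/p)}$. If $p=\infty$, let $d_k=2^{k-1}/q_k$. Put

$$h_k=q_kd_k,\qquad\ell_k=2^{k-1}/h_k .$$

Fix a large $k_0$. For $k\ge k_0$, the number $\ell_k$ is an integer and

$$1\le\ell_k\le2^{k/p},\qquad d_k\ge k^2,\qquad\tfrac14\le d_{k+1}/d_k\le4,\qquad h_k\le h_{k+1}.$$

A *site of stage $k$* is a pair $v=(k,i)$ with $k\ge k_0$ and $1\le i\le\ell_k$. The set

$$I_v=C_k\cap\big[\,2^{k-1}+(i-1)h_k,\ 2^{k-1}+ih_k\big)$$

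has $d_v:=d_k$ elements. Listing them in increasing order defines a non-unital embedding $\iota_v:M_{d_v}\to\mathcal U_k$. The projections $z_v=\iota_v(1)\le c_k$ are pairwise orthogonal.

We use the existence of quantum expanders [Ha, Pi]. There are $r\in\mathbb N$ and $\kappa\in(0,1]$ such that, for every large $d$, some unitaries $g_1,\dots,g_r\in M_d$ satisfy

$$\sum_{i=1}^r\|g_iT-Tg_i\|_2^2\ge\kappa^2\|T\|_2^2\qquad\text{whenever }\operatorname{Tr}T=0.\tag{6}$$

Fix one such tuple in each dimension, and let $g_{v,1},\dots,g_{v,r}$ be the tuple in dimension $d_v$.

Also choose diagonal matrices $g_{v,0}$ with entries $\pm1$ such that

$$\|g_{v,0}-g_{w,0}\|_2^2\ge d\qquad\text{if }v\ne w\text{ and }d_v=d_w=d.$$

This can be done greedily. There are fewer than $2^{\sqrt d}$ sites of dimension $d$. By Hoeffding's inequality, each choice excludes a fraction at most $e^{-d/8}$ of the sign matrices.

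**Lemma 6.1.** *Let $T:\mathbb C^{d_v}\to\mathbb C^{d_w}$ be linear, with $\operatorname{Tr}T=0$ if $v=w$. Then*

$$\sum_{i=0}^r\|g_{w,i}T-Tg_{v,i}\|_2^2\ge(\kappa/4)^2\|T\|_2^2 .$$

*Proof.* Let $\|T\|_2=1$ and call the left side $\delta^2$. The case $v=w$ is (6).

Suppose $v\neq w$ and $d_v=d_w=d$. Write $T=c1+T_0$ with $T_0$ traceless. By (6), $\|T_0\|_2\le\delta/\kappa$. The term $i=0$ gives $|c|\sqrt d\le\delta+2\|T_0\|_2$. So $1\le\delta+3\delta/\kappa\le4\delta/\kappa$.

In the remaining case, taking adjoints if necessary, assume $d_w\le d_v/2$. Then $|T|$ has rank at most $d_v/2$, so its traceless part has squared norm at least $1/2$. Apply the Araki–Yamagami inequality $\||Y|-|Z|\|_2\le\sqrt2\|Y-Z\|_2$ [AY] to $Y=g_{w,i}Tg_{v,i}^*$ and $Z=T$. Together with (6), it gives $\kappa^2/2\le2\delta^2$. ∎

We now define partial isometries on $H$ as strong sums.

* For $0\le i\le r$, let $u_i=\sum_v\iota_v(g_{v,i})$.
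* Let $s=\sum_{k\ge k_0}s^{(k)}$. Here $s^{(k)}\in\mathcal U_k$ is the partial permutation mapping $I_{(k,i)}$ increasingly onto $I_{(k,i+1)}$ for each $i<\ell_k$.
* For $b\in\{0,1\}$, let $s_b=\sum_{k\ge k_0}s_b^{(k)}$, where $s_b^{(k)}$ is defined as follows. Put
$$v=(k,\ell_k),\qquad w_0=(k+1,1),\qquad w_1=(k+1,\ell_{k+1}),\qquad m_k=\min(d_k,d_{k+1}).$$
Then $s_b^{(k)}\in\mathcal U_{k+1}$ is the partial permutation mapping the first $m_k$ points of $I_v+b2^k$ increasingly onto the first $m_k$ points of $I_{w_b}$.

Let $\mathcal A_0$ be the \*-algebra generated by $\mathcal U$ and $u_0,\dots,u_r,s,s_0,s_1$. Let $A=A_p$ be its norm closure.

### 6.2. Simplicity and the trace

We claim that every $y\in\mathcal A_0$ has the following property.

$(\ast)$ For every finite $F\subset\mathbb N_0$ and $\varepsilon>0$, there is a diagonal projection $f\in\mathcal U$ with $f\ge1_F$, $\tau_0(1-f)<\varepsilon$ and $yf\in\mathcal U$.

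For $y\in\mathcal U$, take $f=1$. For the other generators and their adjoints, take $f=c_1+\dots+c_n$ with $n$ large. For sums, multiply the projections.

For a product $yy'$, first choose $f'$ for $y'$ with tolerance $\varepsilon/2$, and choose $k$ with $y'f'\in\mathcal U_k$. Then choose $f$ for $y$ with tolerance $2^{-k}\varepsilon/2$, containing all blocks of length $2^k$ that meet $F$. Let $f''\le f$ be the projection onto the union of the blocks of length $2^k$ wholly contained in $f$. Then $f''\in\mathcal U$ commutes with $\mathcal U_k$, and $\tau_0(1-f'')<\varepsilon/2$. Since

$$yy'f'f''=(yf)f''(y'f')\in\mathcal U,$$

the projection $f'f''$ works. This proves the claim.

*Simplicity.* Let $a\in A$ be positive of norm one. Choose a finitely supported unit vector $\xi$ with $\langle a\xi,\xi\rangle>3/4$, and $y\in\mathcal A_0$ with $\|a-y\|<1/4$. By $(\ast)$, there are $f$ and $k$ with $f\xi=\xi$, with $f,yf\in\mathcal U_k$, and with $\xi$ supported in $[0,2^k)$.

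Let $e\in\mathcal U_k$ be the minimal projection determined by $\xi$. Then $eye=e(yf)e=\langle y\xi,\xi\rangle e$, and $|\langle y\xi,\xi\rangle|>1/2$. So $eae$ is invertible in $eAe$. The ideal generated by $a$ therefore contains $e$, hence $1$.

*The trace.* Let $\tau$ be any state of $A$ extending $\tau_0$. For $y\in\mathcal A_0$, take projections $f_n$ from $(\ast)$ with $\tau_0(f_n)\to1$. Then $yf_n\to y$ in $L^2(A,\tau)$. So $\tau(y)=\lim\tau_0(yf_n)$, and the extension is unique. Moreover,

$$\tau(yy^*)\ge\tau_0\big((yf_n)(yf_n)^*\big)=\tau_0\big((yf_n)^*(yf_n)\big)\longrightarrow\tau(y^*y).$$

Replacing $y$ by $y^*$ gives equality. Thus $\tau$ is the unique tracial state of $A$.

Since $\mathcal U$ is dense in $L^2(A,\tau)$, the weak closure of $A$ in the GNS representation is the hyperfinite II$_1$ factor. This representation is faithful by simplicity. The trace is amenable because the factor is injective.

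### 6.3. The upper bound

Let $p<\infty$ and $0<\alpha<1/p$. Define $L\delta_m=m^\alpha\delta_m$. We use the inequality

$$|m^\alpha-n^\alpha|\le|m-n|\max(m,n)^{\alpha-1}\qquad(m\ne n).$$

It shows at once that $\mathcal U\subset\mathcal W(L)$.

If the $(m,n)$ entry of one of the other generators is nonzero, then for some $k$,

$$\max(m,n)\ge2^{k-1},\qquad|m-n|\le2h_k\le8k^42^{k(1-1/p)}.$$

As $\alpha<1/p$, the numbers $|m^\alpha-n^\alpha|$ are bounded over all such entries. So $\mathcal A_0\subset\mathcal W(L)$. Since $N_L(t)=O(t^{1/\alpha})$, we get $\operatorname{sdim}A\le p$.

### 6.4. The lower bound

Let $(\mathcal A,\pi,D)$ be any spectral triple on $A$, acting on a Hilbert space $K$. Write $P_t=P_t^D$. The algebra $\mathcal A$ need not contain our generators; we use only (3).

**Step 1: a uniform locality estimate.** Fix a site $v$ and put $d=d_v$. The algebra $A\otimes M_d^{\rm op}$ acts on the Hilbert space of linear maps $T:\mathbb C^d\to K$, with norm $\|\cdot\|_2$, by $(a\otimes g)T=\pi(a)Tg$. Consider its elements

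$$\Delta_v=\sum_{i=0}^r|u_i\otimes1-1\otimes g_{v,i}|^2,\qquad E_v=\frac1d\sum_{i,l=1}^d\iota_v(e_{il})\otimes e_{li},$$

where the $e_{il}$ are matrix units. The element $E_v$ is the projection onto the *$v$-intertwiners*. These are the maps $T$ with $\pi(\iota_v(g))T=Tg$ for all $g\in M_d$.

The defining space $H$ is a direct sum of copies of the spaces $\mathbb C^{d_w}$, on which $u_i$ acts as $g_{w,i}$, and of a space on which all $u_i$ vanish. By Lemma 6.1, in this representation

$$\operatorname{sp}\Delta_v\subset\{0\}\cup[\kappa^2/16,\ 4(r+1)],\qquad E_v=1_{\{0\}}(\Delta_v).$$

The defining representation is faithful, so these statements hold in $A\otimes M_d^{\rm op}$.

Consequently a single polynomial, evaluated at $\Delta_v$, approximates $E_v$ within $1/100$ for every $v$. By (3), we can replace the finitely many $\pi(u_i)$ in this polynomial by elements of $\mathcal W(|D|)$, with a further error of at most $1/100$, uniformly in $v$. Right multiplications commute with $P_t$. Applying (3) also to $s,s^*,s_0,s_1$, we obtain $R>0$ such that

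$$\|(1-P_{t+R})E_vP_t\|\le\tfrac1{50},\qquad\|(1-P_{t+R})\pi(y)P_t\|\le\tfrac1{50}\tag{7}$$

for all $t\ge0$, all sites $v$, and all $y\in\{s,s^*,s_0,s_1\}$.

**Step 2: passing between sites without accumulating error.** Say that $v$ is *reached at $t$* if there is a $v$-intertwiner $T$ with

$$\|T\|_2=1,\qquad\|(1-P_t)T\|_2\le\tfrac1{10}.$$

Let $T$ be such a map. Suppose that a site $w$, an element $y\in\{s,s^*,s_0,s_1\}$ and a contraction $J:\mathbb C^{d_w}\to\mathbb C^{d_v}$ satisfy

$$\|E_w(\pi(y)TJ)\|_2\ge\tfrac13.\tag{8}$$

Then $w$ is reached at $t+2R$. Indeed, $T'=E_w(P_{t+R}\pi(y)P_tTJ)$ is a $w$-intertwiner, and (7) gives

$$\|T'\|_2\ge\tfrac13-\tfrac1{10}-\tfrac1{50}>\tfrac15,\qquad\|(1-P_{t+2R})T'\|_2\le\tfrac1{50}.$$

So $T'/\|T'\|_2$ has the required properties.

**Step 3: verifying (8).** Suppose $w$ is adjacent to $v$ in the same stage. Then $\pi(s)T$ or $\pi(s^*)T$ is a $w$-intertwiner of norm one, so (8) holds with $J=1$.

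Now let $v=(k,\ell_k)$. Let $\beta_0,\beta_1\in\mathcal U_{k+1}$ be the projections onto the lower and upper halves of the blocks of length $2^{k+1}$. They commute with $\mathcal U_k$ and sum to $1$. So each $T_b=\pi(\beta_b)T$ is a $v$-intertwiner, and $T_b^*T_b$ is a scalar. For at least one $b$, this scalar is $c/d_k$ with $c\ge1/2$.

For this $b$, let $w=w_b$. Let $J$ identify the first $m_k$ basis vectors and vanish on the others. The columns $\eta_i$ of $Y=\pi(s_b)TJ$ vanish for $i>m_k$. For $i,l\le m_k$, the definition of $s_b$ gives

$$\|\eta_i\|^2=c/d_k,\qquad\pi(\iota_w(e_{il}))\eta_l=\eta_i .$$

Hence

$$\|E_wY\|_2^2=\langle E_wY,Y\rangle=\frac{c\,m_k^2}{d_kd_{k+1}}\ge\frac18 .$$

So (8) holds for the first or the last site of stage $k+1$.

**Step 4: counting eigenvalues.** Since $\pi$ is faithful, the last site of stage $k_0$ has a nonzero intertwiner. It is therefore reached at some $t_*$. By Steps 2 and 3, for $k>k_0$ every site of stage $k$ is reached at

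$$t_k=t_*+2R\sum_{k_0<n\le k}\ell_n .$$

If $T$ is a $v$-intertwiner of norm one, then $T^*T=1/d_v$. So $d_vTT^*$ is a projection below $\pi(z_v)$. For a map $T$ showing that $v$ is reached at $t_k$, this gives

$$\operatorname{Tr}(\pi(z_v)P_{t_k})\ge d_v\|P_{t_k}T\|_2^2\ge d_v/2 .$$

Summing over the orthogonal projections $z_v$ of stage $k$, we obtain

$$N_D(t_k)\ \ge\ \frac{\ell_kd_k}2\ =\ \frac{2^{k-2}}{q_k}\ \ge\ \frac{2^k}{8k^2}.$$

If $p<\infty$, then $t_k=O(2^{k/p})$. So $N_D(t)$ is not $O(t^{p'})$ for any $p'<p$. Together with §6.3, this gives $\operatorname{sdim}A_p=p$.

If $p=\infty$, then $t_k=O(k)$. For small $\beta>0$ we get $\operatorname{Tr}e^{-\beta|D|}\ge e^{-\beta t_k}N_D(t_k)\to\infty$. In particular, $\operatorname{sdim}A_\infty=\infty$. This proves Theorem D. ∎
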